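\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\es}{\emptyset}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\title[Small Julia components of rational maps]{Julia components of a rational map shrink unless a periodic one has a buried side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all rational maps whose Julia components have diameters tending to zero. They are the maps for which every non-trivial periodic Julia component is touched by a Fatou domain from each of its sides. For these maps every wandering Julia component, buried or not, is a point. Nothing is assumed about the critical orbits.
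\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the sizes of the components of the Julia set $J_f$ of a rational map $f$ of degree $d\geq2$. A family of subsets of $\Ch$ is \emph{null} if only finitely many of its members exceed any given positive spherical diameter. A continuum is \emph{trivial} if it is a point.

For polynomials, wandering Julia components are trivial. This is the Branner--Hubbard Conjecture \cite{BH}, proved in \cite{KS,QY}. Zeng \cite{Z1} went on to show that the Julia components of a polynomial form a null family. McMullen's Cantor sets of circles \cite{Mc} show that both statements fail for some rational maps. This leaves the problem of deciding for which rational maps they survive. We solve it completely for the second statement, and we obtain the first one in the same generality.

A Fatou domain $U$ \emph{touches} a Julia component $K$ if $\partial U\cap K\neq\es$. A \emph{side} of $K$ is a component of $\Ch\sm K$. A side is \emph{exposed} if it contains a Fatou domain touching $K$, and \emph{buried} otherwise. The component $K$ is \emph{exposed} if it has an exposed side, and \emph{buried} otherwise.

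\begin{thm}\label{th:main}
For a rational map $f$, the following are equivalent.
\begin{enumerate}
\item The Julia components of $f$ form a null family.
\item Every side of every non-trivial periodic Julia component is exposed.
\end{enumerate}
When they hold, every wandering Julia component of $f$ is a point.
\end{thm}

Polynomials satisfy (2), so Theorem \ref{th:main} contains \cite[Theorem 1.1]{Z1}. It also shows that a rational map cannot have a non-trivial wandering Julia component unless some non-trivial \emph{periodic} component has a buried side, as in McMullen's example.

Pilgrim and Tan \cite{PT} proved that the wandering Julia components of a geometrically finite map are points or Jordan curves. The topology of wandering components of more general maps is studied in \cite{CPT,CPY}. Gao, Xu and Yang \cite{GXY} showed that wandering exposed components are trivial under a non-recurrence assumption, and Zeng \cite{Z2} has recently removed that assumption. These last two results do not apply to buried components. Our second theorem does.

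A \emph{chain} is an infinite sequence $U_0,K_1,U_1,K_2,\ldots$ of distinct Fatou domains $U_j$ and distinct Julia components $K_j$ such that both $U_{j-1}$ and $U_j$ touch $K_j$. Nested preimages of a Herman ring are a typical source of chains. The components $K_j$ accumulate on a single Julia component, the \emph{limit} of the chain, and they do so from a buried side; see Subsection \ref{sub:tree}.

\begin{thm}\label{th:chain}
For every rational map, a wandering Julia component that is the limit of a chain is a point.
\end{thm}

The smallness theorem of \cite{Z1} can also be read as a property of the basin of infinity. In that form it needs no hypothesis at all.

\begin{thm}\label{th:holes}
For every Fatou domain $U$ of a rational map, the components of $\Ch\sm U$ form a null family.
\end{thm}

Theorem \ref{th:main} reduces the size of Fatou domains to the topology of the periodic Julia components.

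\begin{cor}\label{cor:Fatou}
Suppose that every non-trivial periodic Julia component of $f$ is locally connected and has no buried side. Then all Julia components are locally connected, and the Fatou domains form a null family.
\end{cor}

We do not claim that condition (2) is necessary for the triviality of wandering components alone. The following question is not settled here.

\begin{ques}
Suppose that only countably many Julia components of a rational map separate the sphere. Is every wandering Julia component a point?
\end{ques}

\vskip 0.3cm
\emph{Sketch of the proof of Theorem \ref{th:main}.} The main idea comes from \cite{Z1}. Sets near a non-trivial periodic continuum are conformal pullbacks of sets at a definite distance from it. Hence their hyperbolic diameters in the complement of the continuum are bounded, however wild the continuum is. We prove such a bound in every exposed side, for attracting and parabolic domains alike (Proposition \ref{prop:key}).

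In \cite{Z1} the bound is applied after the wandering components are known to be trivial. Here it is also what makes them trivial. We use exposed sides as puzzle pieces. Their boundaries lie in the Julia set, there are infinitely many of them at each level, and an orbit need not return to any compact part of a piece. The hyperbolic bound replaces this missing compactness.

The pieces are organized by the tree of contacts between Fatou domains and Julia components, in the spirit of Shishikura's trees \cite{Sh2}. The orbit of a chain returns infinitely often to one piece. If it meets infinitely many return pieces, two successive first entries give pullbacks of bounded degree, as in \cite[Section 3]{Z1}. These pullbacks may be multiply connected, and we count their degrees as in \cite{Z2}. If the orbit meets only finitely many return pieces, we straighten the return map. Gao and Peng \cite{GP} use such a step for polynomials, to reduce to \cite{QY}. In our setting it yields a rational map for which the buried limit has become exposed, so that the theorem of \cite{Z2} applies.

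This proves Theorem \ref{th:chain}. Under condition (2), it follows that all non-trivial Julia components are exposed and preperiodic. A second use of the hyperbolic bound shows that they form a null family.

\section{Sides and holes}

In this section we describe how Fatou domains touch Julia components, and we prove the hyperbolic bound. If $J_f=\Ch$, all our statements are obvious. So we assume throughout that the Fatou set is non-empty, and hence dense.

A \emph{hole} of a domain $U$ is a component of $\Ch\sm U$. We use the following facts of plane topology \cite{Wh}. The complementary components of a continuum are simply connected. A hole $E$ of $U$ is a \emph{full} continuum, that is, $\Ch\sm E$ is connected. The boundary of a full continuum is connected, and $\partial E=E\cap\partial U$. Every neighborhood of $E$ contains the closure of a Jordan disk $O\supset E$ with $\partial O\subset U$. Two components of a compact set are separated by a Jordan curve in its complement.

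For a continuum $Y$, the set $f^{-1}(Y)$ has at most $d$ components, and each is mapped onto $Y$ \cite[Section 5.7]{Be}. In particular, $f$ maps Julia components onto Julia components. Such a component is \emph{wandering} if its forward images are distinct, and \emph{preperiodic} otherwise. Every Fatou domain is preperiodic \cite{Su}. There are finitely many periodic Fatou domains, and each is an attracting (possibly superattracting) basin, a parabolic basin, a Siegel disk or a Herman ring \cite{Mi,Sh1}. We also need the following theorem.

\begin{thm}[{\cite[Theorem 1.1]{Z2}}]\label{thm:Zeng}
For any rational map of degree at least two, a wandering Julia component that meets the boundary of a Fatou domain is a point.
\end{thm}

\subsection{Contacts}

\begin{lem}\label{lem:contact}
Let $U$ be a Fatou domain touching a Julia component $K$, and let $D$ be the side of $K$ containing $U$. Then $E=\Ch\sm D$ is a hole of $U$, and $\partial E=K\cap\partial U$. No other Fatou domain in $D$ touches $K$.
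\end{lem}

\begin{proof}
The connected set $\Ch\sm D$ contains $K$ and lies in a hole $E$ of $U$. The set $\partial E=E\cap\partial U$ is connected, lies in $J_f$ and meets $K$. Hence $\partial E\subset K$. Thus $D$ avoids $\partial E$. Since $D\supset U$, it avoids $E$, so $E=\Ch\sm D$.

Any other Fatou domain in $D$ lies in another hole of $U$, which is compact and disjoint from $K$.
\end{proof}

Conversely, the boundary of any hole of $U$ lies in a Julia component touched by $U$. So the holes of $U$ correspond bijectively to the Julia components touched by $U$, and trivial holes correspond to trivial components.

\begin{lem}\label{lem:lift}
Let $U,U'$ be Fatou domains and let $K,K'$ be Julia components.
\begin{enumerate}
\item If $U$ touches $K$, then $f(U)$ touches $f(K)$.
\item If $f(U)$ touches $K'$, then $U$ touches a component of $f^{-1}(K')$. If $U'$ touches $f(K)$, then a component of $f^{-1}(U')$ touches $K$.
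\item If $K$ is non-trivial and all sides of $f(K)$ are exposed, then all sides of $K$ are exposed.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (1) and the first half of (2) follow from $f(\ol U)=\ol{f(U)}$. For the second half, take $z\in K$ with $f(z)\in\partial U'$. As $f$ is open, $z$ lies in the closure of $f^{-1}(U')$, and this set has finitely many components.

(3) Let $D$ be a side of $K$, identified with the unit disk by a Riemann map. The set $f^{-1}(f(K))\cap D$ is compact. So for some $r<1$, the annulus $\{r<|z|<1\}$ is mapped into one side $D'$ of $f(K)$. Identify $D'$ with the unit disk too. In these coordinates $|f(z)|\to1$ as $|z|\to1$. By reflection, $f$ extends holomorphically across the unit circle, and it maps the circle onto itself. Hence the image of each annulus $\{r'<|z|<1\}$ contains an annulus of the same form.

Let $U'\subset D'$ be the Fatou domain touching $f(K)$. It meets every such annulus. Therefore $f^{-1}(U')\cap D$ accumulates on $\partial D\subset K$, and one of its finitely many components touches $K$.
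\end{proof}

\subsection{Bounded hyperbolic diameter}
The next proposition extends the estimate in the proof of \cite[Theorem 1.1]{Z1}. The component $K$ may contain a parabolic point, and the holes of $U$ may contain preimages of $U$.

\begin{prop}\label{prop:key}
Let $D$ be an exposed side of a non-trivial Julia component $K$, and let $U\subset D$ be the Fatou domain touching $K$. Then the holes of $U$ contained in $D$ have uniformly bounded diameters in the hyperbolic metric of $D$. In particular, so do the Julia components contained in $D$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:Zeng}, there are $k\geq0$ and $p\geq1$ such that $\Omega=f^k(U)$ and $f^k(K)$ are fixed by $g=f^p$. If $\Omega$ is finitely connected, then so is $U$, and there is nothing to prove. So we assume that $\Omega$ is an attracting or parabolic basin. Let $E$ be the hole of $\Omega$ containing $f^k(K)$. By Lemma \ref{lem:contact}, $g(\partial E)\subset\partial E$.

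\smallskip
\emph{Step 1. Inverse branches near $E$.} Let $W_0\subset\Omega$ be a small disk around the attracting fixed point, or an attracting petal. Choose it so that $g(W_0)\subset W_0$, the set $\ol{W_0}\sm\Omega$ has at most one point, and every compact subset of $\Omega$ is eventually mapped into $W_0$. Let $W_n$ be the component of $g^{-n}(W_0)$ containing $W_0$. These domains are finitely connected and increase to $\Omega$. Moreover $g(W_{n+1})=W_n$, and $\ol{W_n}\sm\Omega$ is finite. Let $X_n$ be the hole of $W_n$ containing $E$. The continua $X_n$ decrease to $E$.

Let $\Sigma$ be the union of the critical points of $g$, the critical values of $f^k$, the set $g^{-1}(E)$ and the closure of $g^{-1}(\Omega)\sm\Omega$. It is a finite union of continua, each of which is a point or avoids $\Omega$. So each of them lies in $E$ or is disjoint from $E$. Fix $N$ so large that $X=X_N$ satisfies
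\begin{equation}\label{eq:X}
X\cap\Sigma\subset E.
\end{equation}
We claim the following.
\begin{itemize}
\item[(a)] No forward $g$-orbit is contained in $X\sm E$.
\item[(b)] Let $\Delta\subset X\sm E$ be a simply connected domain, and let $\widetilde\Delta$ be a component of $g^{-1}(\Delta)$ meeting $X\sm E$. Then $\widetilde\Delta\subset X\sm E$, and $g:\widetilde\Delta\to\Delta$ is conformal.
\end{itemize}

For (a), let $z\in X$ and $g(z)\in X_n$ with $n\geq N$. Let $Y$ be the component of $g^{-1}(X_n)$ containing $z$. It avoids $W_{n+1}\supset W_N$, so it lies in $X$. Since $g(Y)=X_n\supset E$, it meets $g^{-1}(E)$, and hence meets $E$ by \eqref{eq:X}. Thus $z\in Y\subset X_{n+1}$. By induction, a point whose orbit stays in $X$ belongs to every $X_n$, and therefore to $E$.

For (b), note that $\widetilde\Delta$ avoids $W_N$ and $\partial E$, because both sets are forward invariant. Being connected, it lies in $X\sm E$. By \eqref{eq:X} it contains no critical point of $g$. This proves (b).

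\smallskip
\emph{Step 2. The holes of $\Omega$ near $E$.} Take a Jordan disk $O_1\supset E$ with $\partial O_1\subset\Omega$. Choose it so small that $\ol{O_1}$ avoids the holes of $W_N$ other than $X$, as well as the finite set $\ol{W_N}\sm(\Omega\cup E)$. Then $\ol{O_1}\sm\Omega\subset X$. Since $g(\partial E)\subset E$, there is a Jordan disk $O$ with
$$E\subset O\subset O_1,\qquad \partial O\subset\Omega,\qquad g(O\sm E)\subset O_1.$$

The compact set $C=\ol{O_1}\sm(O\cup\Omega)$ is a union of holes of $\Omega$, and it avoids $\ol{W_N}\cup E$. Each of these holes lies in Jordan disks $\Delta'\Subset\Delta$ such that $\partial\Delta'\subset\Omega$ and $\Delta$ avoids $\ol{W_N}\cup E$. In particular $\Delta\subset X\sm E$. Choose finitely many such pairs $(\Delta_i',\Delta_i)$ so that the $\Delta_i'$ cover $C$. Every hole in $C$ then lies in one of the $\Delta'_i$. Let $R$ be the largest hyperbolic diameter of $\Delta_i'$ in $\Delta_i$.

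Let $H\neq E$ be a hole of $\Omega$ in $O$. Then $H\subset X\sm E$, so $g(H)$ avoids $\Omega\cup E$ by \eqref{eq:X}. Hence $g(H)$ lies in a hole other than $E$, and this hole is contained in $O$ or in $C$. We repeat the argument as long as the hole is in $O$. By (a), there is a first $m\geq1$ with $g^m(H)\subset C$, say $g^m(H)\subset\Delta'_i$. Pull $\Delta_i$ back along the orbit of $H$ using (b). We obtain a simply connected domain $\Delta(H)$ with
\begin{equation}\label{eq:collar}
H\subset\Delta(H)\subset X\sm E,
\end{equation}
in which $H$ has hyperbolic diameter at most $R$.

\smallskip
\emph{Step 3. The holes of $U$.} Let $E'=\Ch\sm D$, so that $f^k(\partial E')\subset\partial E$. The sets $f^{-k}(E)$ and $f^{-k}(\Omega)\sm U$ lie in finitely many holes of $U$. So there is a Jordan disk $O'\supset E'$ with $\partial O'\subset U$ such that $O'\sm E'$ avoids these two sets and is mapped into $O$ by $f^k$.

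Let $H'\neq E'$ be a hole of $U$ in $O'$. Then $f^k(H')$ lies in a hole $H\neq E$ of $\Omega$ with $H\subset O$. By \eqref{eq:X} and \eqref{eq:collar}, the component of $f^{-k}(\Delta(H))$ containing $H'$ is mapped conformally onto $\Delta(H)$. It avoids $\partial E'$, so it lies in $D$. By the Schwarz lemma, $H'$ has hyperbolic diameter at most $R$ in $D$.

The remaining holes of $U$ in $D$ lie in the compact subset $\Ch\sm O'$ of $D$, so they are bounded as well.
\end{proof}

\begin{lem}\label{lem:small}
Let $K$ be a non-trivial continuum, and let $D_n$ be components of $\Ch\sm K$. Suppose that the sets $Y_n\subset D_n$ have uniformly bounded hyperbolic diameters in $D_n$, and that $\dist(Y_n,K)\to0$. Then $\diam Y_n\to0$.
\end{lem}

\begin{proof}
It suffices to treat a subsequence along which some points $y_n\in Y_n$ tend to a point $y\in K$. Send another point of $K$ to $\infty$. Then $D_n$ is a simply connected plane domain. By the Koebe distortion theorem, the Euclidean diameter of $Y_n$ is at most a constant times $\dist(y_n,\partial D_n)\leq|y_n-y|$.
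\end{proof}

\section{Wandering ends}

This section is devoted to the limits of chains. Passing to an iterate of $f$ changes neither the components nor the property of being periodic or wandering. So from now on we assume that \emph{all periodic Fatou domains are fixed}.

\subsection{The tree of contacts}\label{sub:tree}
Consider the graph whose vertices are the Fatou domains and the non-trivial exposed Julia components. We join $U$ and $K$ by an edge when $U$ touches $K$.

Let $UK$ be an edge, and let $D$ be the side of $K$ containing $U$. Every vertex other than $K$ lies in a side of $K$. Two such vertices that are adjacent lie in the same side, because their union is connected. By Lemma \ref{lem:contact}, $UK$ is therefore the only edge joining a vertex in $D$ to a vertex outside $D$. Hence the graph has no cycles.

By Lemma \ref{lem:lift}, $f$ acts on the graph, and every path starting at $f(x)$ lifts to a path starting at $x$. Each vertex has at most $d$ preimages. By Theorem \ref{thm:Zeng} and \cite{Su}, every vertex is preperiodic.

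Let $\rho=(U_0,K_1,U_1,\ldots)$ be a chain. By Lemma \ref{lem:contact}, $U_{j-1}$ and $U_j$ lie in different sides of $K_j$. So $K_j$ is non-trivial, and $\rho$ is a simple path in the graph. Let $D_j$ be the side of $K_j$ containing $U_j$, and let $E_j$ be the hole of $U_j$ containing $K_{j+1}$. The same lemma gives
\begin{equation}\label{eq:nest}
K_{j+1}\cup\ol{D_{j+1}}\subset E_j\subset D_j\qquad(j\geq1).
\end{equation}
The \emph{end} of $\rho$ is the full continuum
$$L(\rho)=\bigcap_{j\geq1}D_j=\bigcap_{j\geq1}E_j.$$

A disk around a point of $\partial L(\rho)$ meets $\partial D_j\subset K_j$ for all large $j$. So every point of $\partial L(\rho)$ is a limit of points $z_j\in K_j$. The connected set $\partial L(\rho)$ therefore lies in a Julia component $K(\rho)$. This is the \emph{limit} of the chain. It avoids every $K_j$, so $K(\rho)\subset L(\rho)$. Thus $\Ch\sm L(\rho)$ is a side of $K(\rho)$, and $K(\rho)$ is trivial if and only if $L(\rho)$ is. A Fatou domain touching $K(\rho)$ meets every $D_j$, and hence lies in $L(\rho)$. Consequently,
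\begin{equation}\label{eq:buried}
\Ch\sm L(\rho)\text{ is a buried side of }K(\rho).
\end{equation}

Now fix an invariant Fatou domain $\Omega$. Let $T$ be the component of the graph containing $\Omega$, viewed as a tree with root $\Omega$. Then $f(T)\subset T$. We write $y\succeq x$ if $y=x$ or $y$ is a descendant of $x$. A chain starting at $\Omega$ is called a \emph{ray}.

For a Fatou vertex $U\neq\Omega$ of $T$, the \emph{piece} $D(U)$ is the side of the parent of $U$ that contains $U$. A vertex $y$ of $T$ lies in $D(U)$ if $y\succeq U$, and it avoids $D(U)$ otherwise. If $U'$ is a descendant of $U$, then $\ol{D(U')}\subset D(U)$, as in \eqref{eq:nest}. If $U$ and $U'$ are incomparable, then $D(U')$ avoids the parent of $U$, and hence $\partial D(U)$. Since $U'\not\subset D(U)$, the two pieces are then disjoint. It follows that distinct rays have disjoint ends, and that these ends avoid all vertices of $T$.

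\begin{lem}\label{lem:image}
Let $\rho$ be a chain whose first vertex is mapped into $T$ by $f^k$. There is a unique ray $\rho'$ such that, for each vertex $x$ of $\rho'$, all but finitely many vertices $y$ of $\rho$ satisfy $f^k(y)\succeq x$. Moreover, $f^k(\partial L(\rho))\subset\partial L(\rho')$ and $f^k(K(\rho))=K(\rho')$.
\end{lem}

\begin{proof}
The image of $\rho$ is a path in $T$ that visits each vertex finitely often. So it eventually stays in the subtree of one child of the root, then in the subtree of one child of that vertex, and so on. This defines $\rho'$.

Let $z=\lim z_j\in\partial L(\rho)$ with $z_j\in K_j$. The points $f^k(z_j)$ avoid $L(\rho')$, and they eventually lie in any given piece of $\rho'$. By \eqref{eq:nest}, $f^k(z)\in\partial L(\rho')$. The last assertion follows.
\end{proof}

When $\rho$ is a ray and $k=1$, we write $\rho'=\sigma\rho$. A ray $\rho$ is \emph{wandering} if the rays $\sigma^n\rho$ are distinct.

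\subsection{Pullbacks of pieces}
Let $T_*$ be the finite subtree spanned by the fixed Fatou vertices of $T$ and the vertices of $T$ that $f$ maps to $\Omega$. Define
$$T_0=\bigcup_{n\geq0}f^n(T_*).$$
This is a finite subtree containing the root, and $f(T_0)\subset T_0$. The orbit of every Fatou vertex of $T$ enters $T_0$. A vertex outside $T_0$ has no descendant in $T_0$.

\begin{lem}\label{lem:order}
Let $x\in T$ and $f(x)\notin T_0$. Then $f$ maps the parent of $x$ to the parent of $f(x)$. It maps each descendant of $x$ to a descendant of $f(x)$ at the same distance.
\end{lem}

\begin{proof}
Some neighbor of $x$ is mapped to the parent of $f(x)$. Let $y$ be any such neighbor. Lift the rest of the path from $f(x)$ to $\Omega$. We get a simple path $x,y,\ldots$ ending at a preimage of $\Omega$, which belongs to $T_0$. If $y$ were a child of $x$, the path would stay among the descendants of $x$. This is impossible, since $x\notin T_0$.

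So $y$ is the parent of $x$, and the children of $x$ are mapped to children of $f(x)$. The latter are outside $T_0$, so we conclude by induction.
\end{proof}

Let $V\notin T_0$ be a Fatou vertex of $T$. If $U\in T$ and $f^n(U)=V$,  Lemma \ref{lem:order} shows that $\sigma^n$ sends rays through $U$ to rays through $V$. Conversely, suppose that $\sigma^n\rho$ passes through $V$. Start at a distant vertex of $\rho$ and move towards the root. By Lemma \ref{lem:order}, we reach a vertex $U$ of $\rho$ with $f^n(U)=V$, and this vertex is unique. We call it the \emph{pullback} of $V$ to $\rho$ by $f^n$.

\begin{lem}\label{lem:degree}
Let $U\in T$ be a Fatou vertex with $f^n(U)=V\notin T_0$. Let $S$ be the component of $f^{-n}(D(V))$ containing $U$.
\begin{enumerate}
\item We have $S\subset D(U)$, and $S\supset\partial L(\rho)$ for every ray $\rho$ through $U$.
\item If $\nu$ of the pieces $D(f^j(U))$, $0\leq j<n$, contain a critical point of $f$, then $f^n:S\to D(V)$ has degree at most $d^\nu$.
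\end{enumerate}
\end{lem}

\begin{proof}
(1) The set $\partial D(U)$ lies in the parent of $U$, which $f^n$ maps to the parent of $V$. So $S$ avoids $\partial D(U)$, and $S\subset D(U)$. The union of $\partial L(\rho)$ and the vertices $y\succeq U$ of $\rho$ is connected. By Lemmas \ref{lem:image} and \ref{lem:order}, it is mapped into $D(V)$. So it lies in $S$.

(2) Let $S_j$ be the component of $f^{-1}(D(f^{j+1}(U)))$ containing $f^j(U)$. By (1), $f^j(S)\subset S_j\subset D(f^j(U))$. Pieces are simply connected, so $f$ is injective on $S_j$ unless $D(f^j(U))$ contains a critical point.
\end{proof}

\begin{lem}\label{lem:nice}
Let $U,U'\in T$ be Fatou vertices with $f^a(U)=f^b(U')=V\notin T_0$, where $a>b\geq0$. Then either $D(U)\cap D(U')=\es$ or $\ol{D(U)}\subset D(U')$.
\end{lem}

\begin{proof}
Otherwise $U'\succeq U$. By Lemma \ref{lem:order}, $V\succeq f^b(U)$, and $f^{a-b}$ maps $\{y\succeq f^b(U)\}$ into $\{y\succeq V\}$. So $f^{a-b}$ maps $\{y\succeq V\}$ into itself. The orbit of $V$ then never enters $T_0$, a contradiction.
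\end{proof}

The \emph{first entry time} of a ray $\rho$ to $V$ is the least $r\geq1$ such that $\sigma^r\rho$ passes through $V$.

\begin{lem}\label{lem:first}
Let $V\notin T_0$ be a Fatou vertex. Suppose that $\rho$ has first entry time $r$ to $V$, and let $U$ be the pullback of $V$ to $\rho$ by $f^r$. Then the pieces $D(f^j(U))$, $0\leq j<r$, are pairwise disjoint. Every ray through $U$ has first entry time $r$ to $V$.
\end{lem}

\begin{proof}
Suppose that $D(f^i(U))$ meets $D(f^j(U))$, where $0\leq i<j\leq r$. By Lemma \ref{lem:nice}, $f^i(U)\succeq f^j(U)$. So $\sigma^i\rho$ passes through $f^j(U)$, and $\sigma^{i+r-j}\rho$ passes through $V$. As $i+r-j<r$, this forces $i=0$ and $j=r$.

This proves the first assertion. It also shows that $D(f^i(U))$ avoids $D(V)$ for $0<i<r$, which gives the second.
\end{proof}

There may be infinitely many maximal pieces, but an orbit cannot move through them without repetition.

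\begin{lem}\label{lem:return}
For every ray $\rho$, some Fatou vertex $V\notin T_0$ lies on $\sigma^n\rho$ for infinitely many $n$.
\end{lem}

\begin{proof}
Let $V_n$ be the first Fatou vertex of $\sigma^n\rho$ outside $T_0$. Suppose that $f(V_n)\notin T_0$. Then $f(V_n)$ lies on $\sigma^{n+1}\rho$, so $f(V_n)\succeq V_{n+1}$. If these vertices were different, the pullback of $V_{n+1}$ to $\sigma^n\rho$ would be a Fatou vertex outside $T_0$ that comes before $V_n$. Hence $V_{n+1}=f(V_n)$.

The orbit of every Fatou vertex enters $T_0$. It follows that $f(V_n)\in T_0$ for infinitely many $n$. Only finitely many vertices are mapped into $T_0$, so one of them occurs infinitely often.
\end{proof}

\subsection{Straightening}
We need a variant of the Douady--Hubbard straightening \cite{DH} in which the domains may be multiply connected. The proof is a standard quasiconformal surgery; compare \cite{Sh1}.

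\begin{lem}\label{lem:straight}
Let $\Delta$ be a Jordan disk with analytic boundary. Let $A\Subset\Delta$ be a non-empty open set bounded by finitely many disjoint analytic Jordan curves. Suppose that $F$ is holomorphic near $\ol A$, has no critical point on $\partial A$, and maps $A$ properly onto $\Delta$. Then there are a non-constant rational map $g$ and a homeomorphism $\phi$ of $\Ch$ with the following properties.
\begin{enumerate}
\item $\phi\circ F=g\circ\phi$ on $A$.
\item The set $\phi(\Ch\sm A)$ lies in the basin of an attracting fixed point of $g$, and this point is not in $\phi(\ol\Delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be the closed disk $\Ch\sm\Delta$, and let $G$ be a component of $\Ch\sm A$. The map $F$ sends the boundary curves of $G$ onto $\partial B$ as coverings, say of degrees $d_1,\ldots,d_l$. Put $h(z)=\sum_{j=1}^l(z-j)^{-d_j}$. For large $M$, the set $\{|h|\leq M\}$ is a planar surface with $l$ boundary curves. It is a branched cover of a closed disk under $h$, with the same boundary degrees. Transporting $h$ by diffeomorphisms, we extend $F|_{\partial G}$ to a smooth quasiregular branched covering $G\to B$. This gives a quasiregular extension $\widetilde F:\Ch\to\Ch$ of $F|_A$ with $\widetilde F(\Ch\sm A)=B$.

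One component $G_0$ contains $B$ in its interior. Let $\psi$ be a conformal map from $B$ onto a small closed round disk in $\inter B$ that contains no critical value of $\widetilde F$. Lift $\psi$ by $\widetilde F$ to an embedding $B\to\inter G_0$. This embedding extends to a diffeomorphism of $G_0$ that is the identity near $\partial G_0$. After precomposing $\widetilde F|_{G_0}$ with it, we may assume that $\widetilde F=\psi$ on $B$.

Now $\widetilde F$ is holomorphic on $A\cup\inter B$, and all points of $B$ converge to an attracting fixed point in $\inter B$. An orbit meets $\Delta\sm A$ at most once. Pull back the standard conformal structure of $B$ by the iterates of $\widetilde F$, and keep the standard structure at the points whose orbits stay in $A$. This structure is invariant and has bounded dilatation. Let $\phi$ straighten it, and put $g=\phi\circ\widetilde F\circ\phi^{-1}$.
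\end{proof}

\subsection{Triviality of wandering ends}

\begin{prop}\label{prop:wandering}
The end of a wandering ray is a point.
\end{prop}

\begin{proof}
Let $\rho$ be a wandering ray, and let $V$ be given by Lemma \ref{lem:return}. By Lemma \ref{lem:image}, we may replace $\rho$ by an iterate and assume that it passes through $V$. Let $0=t_0<t_1<\cdots$ be the times $t$ at which $\sigma^t\rho$ passes through $V$. Put
$$\rho_i=\sigma^{t_i}\rho,\qquad L_i=L(\rho_i).$$
Let $Q_i$ be the pullback of $V$ to $\rho_i$ by $f^{t_{i+1}-t_i}$. By Lemma \ref{lem:nice}, $Q_i$ is a descendant of $V$. By Lemma \ref{lem:first} and the uniqueness of pullbacks,
\begin{equation}\label{eq:same}
\text{if $\rho_l$ passes through $Q_i$, then $Q_l=Q_i$.}
\end{equation}
We must show that $L_0$ is a point.

\smallskip
\emph{Case 1. There are infinitely many distinct vertices $Q_i$.} Take $i\geq1$ with $Q_i\notin\{Q_0,\ldots,Q_{i-1}\}$. A ray through $Q_i$ also passes through $V$. So by \eqref{eq:same}, $t_i$ is the first entry time of $\rho$ to $Q_i$.

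Put $t=t_{i+1}$, and let $U$ be the pullback of $V$ to $\rho$ by $f^t$. Then $f^{t_i}(U)=Q_i$. Apply Lemma \ref{lem:first} to the entry of $\rho$ to $Q_i$ and to the entry of $\rho_i$ to $V$. Each critical point of $f$ lies in at most two of the pieces $D(f^j(U))$, $0\leq j<t$. By Lemma \ref{lem:degree}, there is a domain $S$ with $\partial L_0\subset S\subset D(U)$ such that
$$f^t:S\to D(V)\ \text{ is proper of degree at most }\delta=d^{\,4d-4}.$$
As $S$ is planar, this map has at most $2\delta-2$ critical values, by the Riemann--Hurwitz formula.

The continuum $f^t(\partial L_0)$ lies in a Julia component in $D(V)$. By Proposition \ref{prop:key}, some Riemann map identifies $D(V)$ with the unit disk so that $f^t(\partial L_0)\subset\{|z|<r\}$. Here $r<1$ does not depend on $i$. Choose $r\leq a<b<1$ such that $\{a\leq|z|\leq b\}$ contains no critical value and has modulus at least $m=m(r,\delta)>0$.

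Consider the component of the preimage of $\{|z|<a\}$ in $S$ that contains $\partial L_0$. Its outer boundary curve in the simply connected domain $D(U)$ bounds a Jordan disk containing $\partial L_0$, and hence $L_0$. A component of the preimage of $\{a<|z|<b\}$ is attached to this curve from outside. It is an annulus in $D(U)$ that surrounds $L_0$ and has modulus at least $m/\delta$.

Since $V$ is not periodic, different $i$ give different vertices $U$ of $\rho$. So the pieces $D(U)$ shrink to $L_0$. We can therefore select infinitely many disjoint nested annuli around $L_0$, each of modulus at least $m/\delta$. By the Gr\"otzsch inequality, $L_0$ is a point.

\smallskip
\emph{Case 2. There are finitely many distinct vertices $Q_i$.} Call them $P_1,\ldots,P_s$, and let $r_1,\ldots,r_s$ be the corresponding entry times to $V$. By \eqref{eq:same} they are pairwise incomparable. So the pieces $D(P_j)$ are pairwise disjoint, and their closures lie in $D(V)$. Let $S_j\subset D(P_j)$ be the component of $f^{-r_j}(D(V))$ containing $P_j$. Define $F=f^{r_j}$ on $S_j$.

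Take a hyperbolic disk $\Delta\Subset D(V)$ containing all the sets $\ol{D(P_j)}$ and all critical values of $F$. Put $A=F^{-1}(\Delta)$. Lemma \ref{lem:straight} applies and gives $g$ and $\phi$. Let $\mathcal B$ be the attracting basin in that lemma.

By Lemmas \ref{lem:image} and \ref{lem:degree}, we have $\partial L_i\subset A$ and $F(\partial L_i)\subset\partial L_{i+1}$ for all $i$. Thus
\begin{equation}\label{eq:trapped}
\phi(\partial L_i)\cap\mathcal B=\es.
\end{equation}
If $g$ has degree one, then $\Ch\sm\mathcal B$ is a point, and we are done. So we assume that $\deg g\geq2$.

Let $Z\subset\Ch$ be the union of all vertices of $T$. This set is connected. It contains the boundaries of all pieces, and its closure contains every $\partial L_i$. We claim that
$$\phi(Z)\subset\mathcal B.$$
Indeed, let $z\in A$ lie in a vertex $x$. Then $x\succeq P_j$ for some $j$, and $F(z)$ lies in the vertex $f^{r_j}(x)$. By Lemma \ref{lem:order}, the distance in $T$ from $f^{r_j}(x)$ to $V$ equals the distance from $x$ to $P_j$. This is smaller than the distance from $x$ to $V$. So the $F$-orbit of $z$ leaves $A$ after finitely many steps, and the claim follows from Lemma \ref{lem:straight}.

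Being connected, $\phi(Z)$ lies in a single Fatou domain $B\subset\mathcal B$ of $g$. By \eqref{eq:trapped}, $\phi(\partial L_i)\subset\partial B$. Let $K_i'$ be the Julia component of $g$ containing $\phi(\partial L_i)$. It is exposed, and $g(K_i')=K'_{i+1}$. It avoids $\phi(Z)$, and hence the images under $\phi$ of the boundaries of all pieces. Therefore $K_i'\subset\phi(L_i)$.

The ends $L_i$ are pairwise disjoint, because $\rho$ is wandering. So $K_0'$ is a wandering exposed Julia component of $g$. By Theorem \ref{thm:Zeng} it is a point. Hence $\partial L_0$ is a point, and so is $L_0$.
\end{proof}

\section{Proofs of Theorems \ref{th:main}, \ref{th:chain} and \ref{th:holes}}

We keep the assumption that all periodic Fatou domains are fixed.

\begin{proof}[Proof of Theorem \ref{th:holes}]
Suppose that infinitely many holes $H_n$ of $U$ have diameter at least $\epsilon>0$. After passing to a subsequence, they converge in the Hausdorff topology to a non-trivial continuum. It avoids $U$, so it lies in a non-trivial hole $E$, and we may assume that $H_n\neq E$.

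By Lemma \ref{lem:contact}, $\Ch\sm E$ is an exposed side of a non-trivial Julia component. By Proposition \ref{prop:key}, the $H_n$ have bounded hyperbolic diameters in this side. Lemma \ref{lem:small} gives $\diam H_n\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chain}]
Let $\rho$ be a chain such that $K(\rho)$ is wandering. Some iterate $f^k$ maps the first vertex of $\rho$ to a fixed Fatou domain $\Omega$. Take $\Omega$ as the root, and let $\rho'$ be the ray given by Lemma \ref{lem:image}.

The components $K(\sigma^n\rho')=f^{k+n}(K(\rho))$ are distinct, so $\rho'$ is wandering. By Proposition \ref{prop:wandering}, $f^k(K(\rho))$ is a point. Hence so is $K(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
(1)$\Rightarrow$(2). Suppose that a non-trivial Julia component $K$ has a buried side $D$. For a Fatou domain $U_n\subset D$, let $E_n$ be the hole of $U_n$ containing $K$, and let $K_n\subset E_n$ be the Julia component containing $\partial E_n$. Since $D$ is buried, $K_n\neq K$. Hence $K_n\subset D$ and $K\subset\inter E_n$.

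We choose $U_1\subset D$ arbitrarily and continue by induction. Given $U_n$, take a Jordan curve $\gamma$ in the Fatou set that separates $K$ from $K_n$. The connected set $K\cup D$ contains both components, so $\gamma\subset D$. Let $U_{n+1}$ be the Fatou domain containing $\gamma$. Then $E_{n+1}$ contains $K$ and avoids $\gamma$, so it avoids $K_n\supset\partial E_n$. Thus $E_{n+1}\subset\inter E_n$.

We obtain infinitely many distinct Julia components $K_n$, each separating $K$ from $U_1$. Since $K$ and $U_1$ have positive diameters, the diameters of the $K_n$ are bounded below. So (1) fails.

\smallskip
(2)$\Rightarrow$(1). By Lemma \ref{lem:lift}\,(3), all sides of non-trivial preperiodic Julia components are exposed. Fix a root $\Omega$ and its tree $T$. If a ray had a non-trivial end, its limit would have a buried side by \eqref{eq:buried}. The limit would then be wandering, contrary to Theorem \ref{th:chain}. So the ends of all rays are points.

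We claim that every Fatou domain and every non-trivial Julia component is a vertex of $T$. Suppose that $Y$ is an exception. We construct a ray $U_0,K_1,U_1,\ldots$, with sides $D_j$ as in Subsection \ref{sub:tree}, such that $Y\subset D_j$ for all $j$. Start with $U_0=\Omega$ and $D_0=\Ch$.

Suppose that $U_j$ and $D_j$ are given. The set $Y$ lies in a non-trivial hole $E\subset D_j$ of $U_j$. The Julia component $K_{j+1}$ containing $\partial E$ is a child of $U_j$, so it differs from $Y$. Hence $Y$ lies in a side $D_{j+1}\subset E$ of $K_{j+1}$. By Theorem \ref{thm:Zeng}, $K_{j+1}$ is preperiodic, so this side is exposed. Let $U_{j+1}\subset D_{j+1}$ be the Fatou domain touching $K_{j+1}$. The end of the resulting ray contains $Y$, a contradiction. This proves the claim.

In particular, all non-trivial Julia components are preperiodic. This is the last assertion of the theorem.

Now suppose that infinitely many Julia components $J_n$ have diameter at least $\epsilon>0$. After passing to a subsequence, they converge to a non-trivial continuum contained in a Julia component $K$, and $J_n\neq K$. The forward orbit of $K$ is finite.

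Call a side of a component $K'$ in this orbit \emph{special} if it contains a critical point, a periodic Fatou domain or a component of $f^{-1}(f(K'))$. There are finitely many special sides, and all of them are exposed. Any other side of $K'$ is a component of $f^{-1}(\Ch\sm f(K'))$ without critical points. So it is mapped conformally onto a side of $f(K')$. Every side contains a Fatou domain, and Fatou domains are preperiodic. Therefore every side of $K$ is mapped conformally onto a special side by some iterate $f^k$ with $k\geq0$.

Apply Proposition \ref{prop:key} to the finitely many special sides. It follows that the hyperbolic diameter of $J_n$, in the side of $K$ containing it, is bounded independently of $n$. Lemma \ref{lem:small} gives $\diam J_n\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Fatou}]
By Theorem \ref{th:main}, every non-trivial Julia component is a component of the preimage of a periodic one under an iterate of $f$. So it is locally connected. The sides of a locally connected continuum form a null family \cite[Chapter VI]{Wh}.

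We showed above that every Fatou domain is a vertex of $T$. Let $U\neq\Omega$ be a Fatou domain with $\diam U>\epsilon$. Its parent separates $U$ from $\Omega$, so the diameter of the parent is bounded below in terms of $\epsilon$ and $\Omega$. By Theorem \ref{th:main}, there are finitely many possible parents. Each of them has finitely many sides of diameter greater than $\epsilon$. By Lemma \ref{lem:contact}, each such side is the piece of at most one Fatou domain. Hence there are only finitely many such $U$.
\end{proof}

\end{document}
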